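\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\II}{\mathrm{I\!I}}
\DeclareMathOperator{\tr}{tr}

\title[Rank Rigidity with Bounded Asymptote]{Curvature Free Rigidity for Higher Rank Manifolds with Bounded Asymptote}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a rank rigidity theorem in every dimension that assumes no curvature bound and allows focal points. A complete finite volume real-analytic manifold with bounded asymptote has higher Euclidean rank if and only if its universal cover is a Riemannian product or a symmetric space of rank at least two. We also show, for arbitrary complete smooth metrics of finite volume, that if every geodesic has a nonzero parallel normal Jacobi field, then every geodesic lies in a flat plane.
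\end{abstract}

\maketitle

\section{Introduction}

A complete Riemannian manifold has \emph{higher Euclidean rank} if along every geodesic there is a nonzero parallel normal field that spans planes of curvature zero with the velocity. In the absence of conjugate points such a field is a Jacobi field (Lemma \ref{riccati}). Riemannian products and symmetric spaces of rank at least two have higher rank. The rank rigidity problem asks when there are no other examples.

Ballmann \cite{Ba} and Burns and Spatzier \cite{BS} solved this problem for finite volume manifolds of bounded nonpositive curvature. Eberlein and Heber \cite{EH} removed the lower curvature bound, and Watkins \cite{Wa} replaced nonpositive curvature by the absence of focal points. Some hypothesis is needed, since Spatzier and Strake \cite{SS} constructed closed, locally irreducible, nonsymmetric manifolds of higher rank. Without any such hypothesis, Molina and Olmos \cite{MO} obtained rigidity when the geodesics lie in compact flats, and Bettiol and Schmidt \cite{BeS} obtained it in dimension three. Lin \cite{Li} proved the three-dimensional theorems for hyperbolic and spherical rank.

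The proofs in \cite{Ba,BS,EH,Wa} use two consequences of the absence of focal points: bounded Jacobi fields are parallel, and geodesics at bounded distance bound flat strips. This paper gives a proof that uses neither. It applies to the following class, introduced by Eschenburg \cite{Es}. A complete manifold has \emph{bounded asymptote} if it has no conjugate points and there is a constant $C$ such that every stable Jacobi field satisfies $|J(t)|\leq C|J(0)|$ for $t\geq0$. Manifolds without focal points satisfy this with $C=1$. The class also contains all closed manifolds with Anosov geodesic flow, which can have focal points \cite{Gu}, and it is closed under products.

\begin{mainthm}\label{A}
A complete, finite volume, real-analytic Riemannian manifold with bounded asymptote has higher Euclidean rank if and only if its universal cover is a Riemannian product or a symmetric space of rank at least two.
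\end{mainthm}

The first step is to integrate parallel Jacobi fields. A \emph{$k$-flat} is a totally geodesic isometric immersion of $\R^k$. Flats were constructed in \cite{BBE} for nonpositive curvature and in \cite{Wa} in the absence of focal points. Molina and Olmos \cite{MO} remark that outside nonpositive curvature there is no apparent reason to expect such integrability. We find that recurrence alone produces flat planes.

\begin{mainthm}\label{B}
Let $M$ be a complete smooth Riemannian manifold of finite volume in which every geodesic has $k\geq2$ linearly independent parallel Jacobi fields. Then every geodesic lies in a $2$-flat. If $M$ has bounded asymptote, then every geodesic lies in a $k$-flat.
\end{mainthm}

Theorem \ref{A} does not settle rank rigidity for all manifolds without conjugate points, since our proof uses the bound on stable Jacobi fields. It also assumes analyticity, so it extends the theorems of \cite{Ba,BS,EH,Wa} only for analytic metrics. Analyticity is first used in Section \ref{wall}. Finite volume is used only through the density of recurrent vectors.

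Our method is to differentiate the space of parallel Jacobi fields with respect to the initial velocity. The derivative satisfies a system of ordinary differential equations along geodesics, and recurrence forces part of it to vanish. This gives flats. The remaining part is a commuting family of operators with real eigenvalues, which provides each regular flat with roots and walls. The main difficulty is that distinct root spaces are not known to be orthogonal. To overcome it, we rotate a flat about a wall until a certain skew-symmetric form can be expressed by the symmetric stable Riccati operator. This step is related to the fact that Killing fields on closed manifolds without conjugate points are parallel \cite{DS}. It shows that the distance to a wall is invariant under parallel translation. We then finish, as Ballmann did, with the holonomy theorem of Berger and Simons.

Section \ref{prelim} fixes notation. Section \ref{evolution} derives the evolution equations and constructs flats. Sections \ref{flats} and \ref{wall} study the structure along a flat and near a wall. The main theorems are proved in Section \ref{rigidity}.

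\section{Preliminaries}\label{prelim}

Throughout, $M$ is a complete connected Riemannian manifold of finite volume and dimension at least two. We put $R(x,y)=[\nabla_x,\nabla_y]-\nabla_{[x,y]}$ and $R_v=R(\cdot,v)v$. For $v\neq0$, let $\gamma_v$ be the geodesic with initial velocity $v$, and let $\phi_t$ be the geodesic flow. A prime denotes covariant differentiation along $\gamma_v$. Vectors are extended along $\gamma_v$ by parallel translation unless stated otherwise, and $R$ abbreviates $R_{\gamma_v'(t)}$.

A vector $v$ is \emph{recurrent} if $\phi_tv\to v$ along a sequence of times tending to $+\infty$ and along one tending to $-\infty$. We call the terms $t_j$ of the first sequence \emph{return times}. By Poincar\'e's theorem, recurrent vectors are dense. A tensor that is continuous near a recurrent vector is bounded at its return times.

\subsection{The Regular Set}
For $0\neq v\in T_pM$, let $F_v\subset T_pM$ be the space of initial values of parallel Jacobi fields along $\gamma_v$. It contains $v$, and its dimension is the \emph{rank} of $v$. Put $N_v=F_v^\perp$. Both spaces are parallel along $\gamma_v$.

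The rank is upper semicontinuous. Hence the \emph{regular set} $\Reg$, on which it is locally constant, is open, dense and flow invariant. Near a regular vector, $F_v$ is the kernel of $\int_{-T}^TR^2\,dt$ for a single large $T$. Thus $F$ and $N$ are smooth bundles over $\Reg$, as in \cite{BBE,Wa}.

\subsection{Stable Jacobi Fields}
Suppose that $M$ has no conjugate points. The following facts are standard \cite{Gr,Es}. Let $U_v^T$ be the symmetric operator that sends $J(0)$ to $J'(0)$ for the Jacobi fields with $J(T)=0$. As $T\to\infty$ these converge to an operator $U_v$. Along every geodesic, $U$ solves the Riccati equation $U'+U^2+R=0$. So does $U^+_v=-U_{-v}$, and $U^+\geq U$.

Define $A(t)$ by $A'=UA$ and $A(0)=I$. The \emph{stable} Jacobi fields are the fields $A\eta$. Write
\[
A^{-*}=(A^*)^{-1},\qquad H=A^{-1}A^{-*},\qquad \Phi(t)=\int_0^tH.
\]
Then $(A^{-*})'=-UA^{-*}$. Every Jacobi field satisfies $J'-UJ=A^{-*}\sigma$ for a constant vector $\sigma$, and $U_v-U_v^T=\Phi(T)^{-1}$.

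If $M$ has bounded asymptote, then $|A(t)A(s)^{-1}|\leq C$ for $t\geq s$, and so
\begin{equation}\label{lower}
|A^{-*}(t)\sigma|\geq|\sigma|/C,\qquad \Phi(t)\geq t/C^2\qquad(t\geq0).
\end{equation}
In particular $|U-U^T|\leq C^2/T$. Therefore $U_v$ \emph{is continuous in} $v\neq0$.

\begin{lem}\label{riccati}
Let $V$ be a symmetric solution of the Riccati equation along an entire geodesic, on a parallel $R$-invariant subbundle. If $n$ is a parallel section with $\ip{Rn}{n}\equiv0$, then $Vn=0$ and $Rn=0$.
\end{lem}

\begin{proof}
Let $|n|=1$ and $f=\ip{Vn}{n}$. Then $f'=-|Vn|^2\leq-f^2$. Only the zero function satisfies this inequality on all of $\R$. Hence $Vn=0$, and $Rn=-(Vn)'-V^2n=0$.
\end{proof}

Consequently $U$ and $U^+$ vanish on $F_v$ and preserve $N_v$.

\begin{lem}\label{split}
Suppose that $M$ has bounded asymptote. In $N=N_v$ let
\[
N^-=\{\eta: A(t)\eta\to0\text{ as }t\to\infty\},\qquad N^0=N\cap(N^-)^\perp,\qquad N^1=(U^+-U)N.
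\]
\begin{enumerate}
\item If $\sigma\in N^0$, then $A^{-*}\sigma$ is bounded on $\R$. If $\sigma\in N$ and $A^{-*}\sigma$ is bounded along a sequence of times tending to $+\infty$, then $\sigma\in N^0$.
\item $N=N^0+N^1$.
\end{enumerate}
\end{lem}

\begin{proof}
The seminorm $\|\eta\|=\limsup_{t\to\infty}|A(t)\eta|$ has kernel $N^-$, and $\|\eta\|\leq C|A(t)\eta|$ for every $t\in\R$. If $\sigma\in N^0$, there is a constant $c$ with $|\ip{\sigma}{\eta}|\leq c\|\eta\|$ for all $\eta$. This gives $|A^{-*}\sigma|\leq cC$. The converse follows from $\ip{\sigma}{\eta}=\ip{A^{-*}\sigma}{A\eta}$.

The orthogonal complement of $N^0+N^1$ in $N$ is $N^-\cap\ker(U^+-U)$. For $\eta$ in this space, $A\eta$ is also stable along the reversed geodesic. Hence $|\eta|\leq C|A(t)\eta|$ for $t\geq0$, and $\eta=0$.
\end{proof}

\section{Evolution Equations Along Regular Geodesics}\label{evolution}

In this section no assumption on conjugate points is made unless it is stated.

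\begin{dfn}
Let $v\in\Reg\cap T_pM$, $w\in F_v$ and $a\in T_pM$. Extend $w$ to a local section of $F$. Define $B(a,w)\in N_v$ to be the $N$-component of the derivative of this section in the direction $a$ within the fiber $T_pM$. Define $S_w\colon N_v\to N_v$ by $S_wa=B(a,w)$.
\end{dfn}

These objects do not depend on the extension. We have $B(v,w)=0$ and $B(a,v)=a^N$, so $S_v=I$.

\begin{lem}\label{variation}
The $N$-component of the horizontal derivative of a section $w$ of $F$ in the direction $a$ is $-B'(a,w)$. Moreover,
\begin{gather}
B''(a,w)+B(Ra,w)=(R(a,v)w)^N,\label{e1}\\
RB(a,w)+R(w,a)v+R(w,v)a=0,\label{e2}\\
RB'(a,w)=(\nabla_aR)(w,v)v.\label{e3}
\end{gather}
\end{lem}

\begin{proof}
Denote the horizontal derivative by $B^h$. Take a variation $\gamma_s$ of $\gamma_v$ by geodesics with Jacobi field $J$, and parallel Jacobi fields $w_s$ along $\gamma_s$. Then
\[
(\nabla_sw)^N=B(J',w)+B^h(J,w),\qquad (\nabla_sw)'=R(v,J)w.
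\]
Differentiate the first identity along $\gamma_v$ and compare it with the second. Since $J$ and $J'$ are arbitrary at a given time, we get $B^h=-B'$ and \eqref{e1}. Equations \eqref{e2} and \eqref{e3} are the vertical and horizontal derivatives of the identity $R(w,v)v=0$.
\end{proof}

\begin{lem}\label{ode}
Let $x,w\in F_v$, $z=B(w,w)$ and $y=\frac12\big(B(x,w)-B(w,x)\big)$. Then $B''(x,w)=R(x,v)w$, and
\[
z''=-Rz,\qquad \ip{Rz}{z}=0,\qquad y''=\tfrac13Ry,\qquad y'''=-Ry'.
\]
\end{lem}

\begin{proof}
Put $\rho(x,w)=R(x,v)w$. The first Bianchi identity gives $R(x,w)v=\rho(x,w)-\rho(w,x)$. Thus \eqref{e2} reads
\[
RB(x,w)=\rho(x,w)-2\rho(w,x).
\]
It follows that $\rho$ takes values in $N$, and \eqref{e1} becomes $B''(x,w)=\rho(x,w)$. Taking symmetric and skew parts gives $z''=-Rz$ and $y''=\frac13Ry$. It also gives $R(x,w)v=2y''$. By \eqref{e3} and the second Bianchi identity,
\[
2Ry'=(\nabla_xR)(w,v)v-(\nabla_wR)(x,v)v=-(\nabla_vR)(x,w)v=-2y'''.
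\]
Finally, choose $w_s\in F_{v+sw}$ smoothly with $w_0=w$. Then
\[
0=\ip{R_{v+sw}w}{w}=\ip{R_{v+sw}(w_s-w)}{w_s-w}=s^2\ip{R_vz}{z}+O(s^3).\qedhere
\]
\end{proof}

\begin{prop}\label{vanish}
On $\Reg$ we have $B(w,w)=0$ for all $w\in F$. If $M$ has bounded asymptote, then $B(x,w)=0$ for all $x,w\in F$.
\end{prop}

\begin{proof}
Let $v\in\Reg$ be recurrent. By Lemma \ref{ode}, $(|z|^2)''=2|z'|^2$. So $|z|^2$ is convex, and it is bounded along sequences tending to both ends of $\R$. Hence it is constant and $z'=0$. Then $z$ is a parallel Jacobi field with values in $N$, so $z=0$. By density this holds on all of $\Reg$.

Now suppose that $M$ has bounded asymptote. By Lemma \ref{ode}, the fields
\[
Y_0=y',\qquad Y_1=2ty'-y,\qquad Y_2=t^2y'-ty
\]
are Jacobi fields. Write $Y_i'-UY_i=A^{-*}\sigma_i$. Since $t^2Y_0-tY_1+Y_2=0$ and $t^2Y_0'-tY_1'+Y_2'=-y$, we have
\[
y=-A^{-*}(t^2\sigma_0-t\sigma_1+\sigma_2).
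\]
The left side is bounded at return times, so \eqref{lower} forces $\sigma_0=\sigma_1=0$. Thus $Y_1$ is stable, hence bounded for $t\geq0$, and therefore $y'(t_j)\to0$. This holds for all $x,w\in F_v$, so the tensor $y'$ vanishes at $v$. By density it vanishes on $\Reg$. Then $Ry=3y''=0$, so $y$ is a parallel Jacobi field with values in $N$, and $y=0$.
\end{proof}

\begin{prop}\label{flat}
Let $v\in\Reg\cap T_pM$. If $E\subset F_v$ is a plane containing $v$, then $\exp_p|_E$ is a flat. If $M$ has bounded asymptote, the same holds for $E=F_v$.
\end{prop}

\begin{proof}
Start at $v$ in a direction $w\in E$. Consider the curve in $T_pM$ whose velocity is parallel for the connection that the bundle $F$ inherits from $T_pM$, and transport $E$ along it by the same connection. By Proposition \ref{vanish}, $B$ vanishes on the transported space. Hence the curve is a straight line and $E$ is constant along it. It follows that $E\subset F_{\tilde v}$ for all $\tilde v\in E$ close to $v$. The size of this neighborhood is uniform for $v$ in compact subsets of $\Reg$.

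Let $\mathcal O\subset E$ be the open cone spanned by these vectors $\tilde v$. For $w\in E$, the field $tw$ is a Jacobi field along $\gamma_{\tilde v}$. So on $\mathcal O$ the differential of $\exp_p$ is radial parallel translation, and $\exp_p|_{\mathcal O}$ is an isometric immersion. If $x\in E$ is translated along the geodesics $\gamma_{\tilde v+sw}$, then
\[
(\nabla_sx)'=tR(\gamma',w)x=-tB''(w,x)=0.
\]
Thus $\nabla_sx=0$, and the immersion is totally geodesic.

If $v$ is recurrent, apply this at vectors $\phi_tv$ close to $v$ with $t\to-\infty$. The corresponding cones have a fixed aperture, so they contain arbitrarily large balls about the point that maps to $\gamma_v(0)$. Hence $\exp_p|_E$ is a flat. Limits of flats are flats, so the conclusion holds for all $v\in\Reg$.
\end{proof}

\section{Local Structure Along Flats}\label{flats}

From now on $M$ has bounded asymptote. Fix $v\in\Reg$, and write $F=F_v$ and $N=N_v$. We identify $F$ with the flat $\exp(F)$ and with each of its tangent spaces. Let $\nu$ be the normal bundle, so that $\nu_0=N$. For $x\in F$, the operator $R_x$ vanishes on $F$ and preserves $\nu$.

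\subsection{Jacobi Fields Along a Flat}
Moving $v$ in $\Reg$ produces a variation of $F$ through flats. The normal part $Z$ of the variation field is a section of $\nu$ which is a Jacobi field along every line in $F$. Lemma \ref{variation} and Proposition \ref{vanish} give
\begin{equation}\label{jet}
\nabla_wZ=S_wZ'-S_w'Z\qquad(w\in F)
\end{equation}
along $\gamma_v$. The same formula holds at every regular vector tangent to the flat whose rank is $\dim F$, with $S$ and the prime referring to that vector. By \eqref{jet}, $Z$ is determined linearly by $(Z(0),Z'(0))$, and every pair in $N\oplus N$ occurs. Let $\W$ be the vector space of these sections.

For $q,x\in F$ define a skew form on $\W$ by
\[
\omega_x(q)(Z,\tilde Z)=\ip{\nabla_xZ}{\tilde Z}(q)-\ip{Z}{\nabla_x\tilde Z}(q).
\]
It is linear in $x$ and constant along the line $q+\R x$. This is the Killing equation on Euclidean space. Therefore
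\begin{equation}\label{killing}
\omega_x(q)=\omega_x(0)+\Omega(q,x),
\end{equation}
where $\Omega$ is bilinear and skew in $(q,x)$.

\begin{lem}\label{symmetric}
At every regular vector, $S_wU-S_w'$ and $S_wU^+-S_w'$ are symmetric operators on $N$.
\end{lem}

\begin{proof}
The second assertion is the first one at $-v$. By continuity, we may assume that $v$ is recurrent. Put $V=S_wU-S_w'$ and $c=V-V^*$. For $Z,\tilde Z\in\W$ write $P=Z'-UZ$ and $\tilde P=\tilde Z'-U\tilde Z$. By \eqref{jet},
\begin{equation}\label{omega}
\omega_w(tv)(Z,\tilde Z)=\ip{S_wP}{\tilde Z}-\ip{Z}{S_w\tilde P}+\ip{cZ}{\tilde Z},
\end{equation}
and the left side is affine in $t$.

First take $Z=A\eta$ and $\tilde Z=A\tilde\eta$. Then $\ip{cA\eta}{A\tilde\eta}$ is affine in $t$ and bounded at return times. So it is the constant $\ip{c_0\eta}{\tilde\eta}$, where $c_0=c(0)$. It vanishes if $\eta\in N^-$.

Next take $Z=A\Phi\sigma$ and $\tilde Z=A\Phi\tilde\sigma$ with $\sigma,\tilde\sigma\in N^0$. Here $P=A^{-*}\sigma$ is bounded by Lemma \ref{split}, and
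\[
|Z(t)|\leq\int_0^t|A(t)A(s)^{-1}|\,|A^{-*}(s)\sigma|\,ds=O(t).
\]
The same holds for $\tilde P$ and $\tilde Z$. Let $\Phi_0$ be the compression of $\Phi$ to $N^0$. As $c_0$ is skew and vanishes on $N^-$, \eqref{omega} gives
\[
\ip{c_0\Phi_0(t_j)\sigma}{\Phi_0(t_j)\tilde\sigma}=O(t_j).
\]
Since $\Phi_0(t)\geq t/C^2$, the form $c_0$ on $N^0$ has norm $O(1/t_j)$. Hence $c_0=0$.
\end{proof}

Let $G\subset\W$ consist of the sections that are stable along $\gamma_v$. Define $A(q)\colon N\to\nu_q$ by $A(q)Y(0)=Y(q)$ for $Y\in G$. This extends the earlier $A$ from the line $\R v$ to the flat. For $\eta\in N$, let $Z_\eta\in\W$ satisfy $Z_\eta(0)=0$ and $Z_\eta'(0)=\eta$. Define $\sigma_x(q)\in\operatorname{End}(N)$ by
\[
\ip{\sigma_x(q)\eta}{Y(0)}=\omega_x(q)(Z_\eta,Y)\qquad(Y\in G).
\]
By \eqref{jet} and \eqref{killing},
\[
\sigma_x(q)=S_x+l(q,x),
\]
where $l$ is bilinear and skew with values in $\operatorname{End}(N)$. Here and below, $S_x$ without an argument is evaluated at $v$.

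\begin{lem}\label{global}
The operator $A(q)$ is invertible for every $q\in F$, and $U_x=(\nabla_xA)A^{-1}$ is symmetric for every $x\in F$. With $H=A^{-1}A^{-*}$, the following hold on $F$:
\begin{gather}
\partial_x(H\sigma_y)=\partial_y(H\sigma_x),\label{closed}\\
A^{-*}l(x,y)=U_xA^{-*}\sigma_y-U_yA^{-*}\sigma_x.\label{l}
\end{gather}
Along $\gamma_v$ we have
\begin{equation}\label{conj}
S_w(\phi_tv)=A^{-*}\big(S_w+t\,l(v,w)\big)A^*.
\end{equation}
\end{lem}

For the rest of this section, $U_x$ has the meaning given in this lemma. The proof shows that for $x=v$ it is the stable operator.

\begin{proof}
Let $Y\in G$. It is the limit of the sections $Y_T\in\W$ with $Y_T(0)=Y(0)$ and $Y_T(Tv)=0$. The geodesic starting at $q$ with velocity $v_T=v-q/T$ reaches $Tv$ at time $T$. Hence $\nabla_{v_T}Y_T=U^T_{v_T}Y_T$ at $q$. Letting $T\to\infty$, we find that $Y$ is stable along every line $q+\R v$.

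For $q$ near $0$, the translate of $v$ to $q$ is regular of the same rank. There \eqref{jet} gives $\nabla_wY=(S_wU-S_w')Y$. By Lemma \ref{symmetric}, $\omega_w(q)$ vanishes on $G\times G$ for these $q$. By \eqref{killing}, it does so for all $q$. Thus, wherever $A$ is invertible, $U_x$ is symmetric and
\begin{equation}\label{P}
\nabla_xZ_\eta-U_xZ_\eta=A^{-*}\sigma_x\eta.
\end{equation}
Along $\gamma_v$ we have $\sigma_v=I$. By \eqref{jet}, the left side of \eqref{P} for $x=w$ is $S_w(\phi_tv)$ applied to the left side for $x=v$. This proves \eqref{conj}.

The functions $\tr S_w(\phi_tv)^k$ are therefore polynomials in $t$. They are constant when $v$ is recurrent, and so for all $v\in\Reg$ by continuity. Their leading terms show that $l(v,w)$ is nilpotent. Consequently $\sigma_v(q)=I+l(q,v)$ is invertible. If $Y\in G$ vanishes at $q$, then so does $\nabla_vY$, because $Y$ is stable along $q+\R v$. Then $Y(0)$ is orthogonal to the image of $\sigma_v(q)$, and $Y=0$. So $A(q)$ is invertible.

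Equation \eqref{P} says that $\partial_x(A^{-1}Z_\eta)=H\sigma_x\eta$, which gives \eqref{closed}. Expanding \eqref{closed} with $\partial_xH=-2A^{-1}U_xA^{-*}$ gives \eqref{l}.
\end{proof}

We regard $H$ as a field of positive definite bilinear forms on $N$, and write $\dot H=\partial_vH$.

\begin{lem}\label{kernel}
Let $\eta\in N$.
\begin{enumerate}
\item If $\dot H\eta=0$ along the line $\R v$, then $\eta=0$.
\item If $S_x\eta=0$, then $l(x,y)\eta=0$ for all $y\in F$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The field $n=A^{-*}\eta$ satisfies $Un=0$. Hence $n'=0$, and $Rn=0$ by the Riccati equation. So $\eta\in F\cap N$.

(2) We may assume $x\neq0$. On the line $\R x$ we have $\sigma_x\eta=0$. Put $n=A^{-*}\sigma_y\eta$ and $m=A^{-*}l(x,y)\eta$. Then $m=U_xn$ by \eqref{l}. Thus $\nabla_xn=-U_xn+m=0$ and $\nabla_xm=-U_xm$. The function $f=\ip{m}{n}$ satisfies $\partial_xf=-|m|^2$ and $|f|\leq|m||n|$ on the whole line, with $|n|$ constant. As in Lemma \ref{riccati}, $m=0$.
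\end{proof}

\subsection{Roots}

\begin{prop}\label{commute}
For every $v\in\Reg$, we have $l=0$, the operators $S_x$ commute, and
\begin{equation}\label{transport}
\partial_xH=\dot HS_x\qquad\text{on }F.
\end{equation}
If $v$ is recurrent, each $S_x$ is diagonalizable over $\R$.
\end{prop}

\begin{proof}
Let $v$ be recurrent. Fix $w\in F$ independent of $v$, and put $a=S_w$.

\emph{Step 1: $l(v,w)=0$.} Let $\sigma\in N^0$. By \eqref{conj} and Lemma \ref{split}, the vector $A^{-*}(a\sigma+t\,l(v,w)\sigma)$ is bounded at return times. By \eqref{lower}, $l(v,w)\sigma=0$. Lemma \ref{split} then gives $a\sigma\in N^0$.

Let $\Delta=U^+-U\geq0$. By Lemma \ref{symmetric}, $a\Delta$ is symmetric. So $a$ preserves $N^1$ and is self-adjoint there for the inner product $\ip{\Delta^{-1}\cdot}{\cdot}$. In particular $N^1$ is spanned by real eigenvectors. If $a\eta=\lambda\eta$, then $S_{w-\lambda v}\eta=0$, and Lemma \ref{kernel}(2) gives $l(w,v)\eta=0$. Since $N=N^0+N^1$, Step 1 follows.

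On the plane spanned by $v$ and $w$, equation \eqref{closed} now reads $\partial_wH=\dot Ha$. Thus $a$ is symmetric with respect to $\dot H$. Extend all forms complex bilinearly. Distinct generalized eigenspaces of $a$ are orthogonal for $\dot H$, and so also for $\partial_wH$. Hence $H(\eta,\zeta)$ is constant on this plane whenever $\eta$ and $\zeta$ lie in distinct generalized eigenspaces.

\emph{Step 2: the eigenvalues of $a$ are real.} Suppose that $a\eta=\lambda\eta$ with $\lambda\notin\R$, and let $\zeta$ lie in the generalized eigenspace of $\lambda$. The function $h=H(\eta,\zeta)$ satisfies $\partial_wh=\lambda\partial_vh$. So $h(tv+sw)$ is an entire function of $t+\lambda s$. It is bounded, since
\[
|h|^2\leq H(\eta,\bar\eta)H(\zeta,\bar\zeta)
\]
and both factors are constant. By Liouville's theorem $h$ is constant. Therefore $\dot H\eta=0$, and $\eta=0$ by Lemma \ref{kernel}(1).

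\emph{Step 3: $a$ is diagonalizable.} Let $E$ be the generalized eigenspace of a real eigenvalue $\lambda$. Put $b=a-\lambda$ and $\xi=w-\lambda v$, so that $\partial_\xi H=\dot Hb$. Since $N^0$ and $N^1$ are invariant, $E=(E\cap N^0)+(E\cap N^1)$, and $b$ vanishes on the second summand. For $\eta\in E\cap N^0$,
\[
H(tv+s\xi)(\eta,\eta)=\sum_{j\geq0}\frac{s^j}{j!}f_j^{(j)}(t),\qquad f_j(t)=H(tv)(b^j\eta,\eta).
\]
The sum is finite, and each $f_j$ is bounded on $\R$ by Lemma \ref{split}. Suppose that the largest $j$ with $f_j^{(j)}\not\equiv0$ is positive. As $H$ is positive for all $s$, this $j$ is even and $f_j^{(j)}\geq0$. Then $f_j^{(j-2)}$ is convex and nonconstant, so it tends to $+\infty$ at one end of $\R$. This contradicts the boundedness of $f_j$.

Hence $\dot H(b\eta,\eta)=0$ on $\R v$. By polarization, $b\eta$ is $\dot H$-orthogonal to $E\cap N^0$. It is $\dot H$-orthogonal to $E\cap N^1$ because $\dot Hb$ is symmetric, and also to the other generalized eigenspaces. By Lemma \ref{kernel}(1), $b\eta=0$.

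\emph{Step 4.} If $a\eta=\lambda\eta$, then Lemma \ref{kernel}(2) and Step 1 give $l(w,y)\eta=\lambda\,l(v,y)\eta=0$ for all $y$. Eigenvectors span $N$ and $w$ was arbitrary, so $l=0$. Now \eqref{closed} reads $(\partial_xH)S_y=(\partial_yH)S_x$. Taking $y=v$ gives \eqref{transport}. Substituting back gives $\dot H[S_x,S_y]=0$, so $[S_x,S_y]=0$ by Lemma \ref{kernel}(1).

Finally, \eqref{l} at the origin reads $l(x,y)=U_xS_y-U_yS_x$, with $U_x=S_xU-S_x'$. This is continuous in $v$. Hence $l=0$ on all of $\Reg$, and \eqref{transport} and commutativity follow there as well.
\end{proof}

Let $\Reg'\subset\Reg$ be the set on which the number of joint eigenvalues of the $S_x$ is locally constant. It is open, dense and flow invariant. On $\Reg'$ the joint eigenvalues and generalized eigenspaces vary smoothly. By the density of recurrent vectors, the $S_x$ are simultaneously diagonalizable over $\R$ at every $v\in\Reg'$. Since $S_v=I$, we can write
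\[
N=\bigoplus_\alpha N_\alpha,\qquad S_x=\frac{\ip{\alpha}{x}}{\ip{\alpha}{v}}\ \text{ on }N_\alpha,
\]
where the $\alpha$ are distinct unit vectors in $F$ with $\ip{\alpha}{v}>0$.

\begin{dfn}
The vectors $\alpha$ are the \emph{roots} of $v$, the spaces $N_\alpha$ are its \emph{root spaces}, and the hyperplanes $F\cap\alpha^\perp$ are its \emph{walls}.
\end{dfn}

The root spaces are not yet known to be mutually orthogonal.

\begin{prop}\label{roots}
Let $v\in\Reg'$.
\begin{enumerate}
\item The roots are parallel along $\gamma_v$, and the root spaces at $\phi_tv$ are $A^{-*}(t)N_\alpha$.
\item $\ip{UN_\alpha}{N_\beta}=0$ for $\alpha\neq\beta$.
\item For every nonzero $u\in F$, we have $F_u=F\oplus\bigoplus_{\ip{\alpha}{u}=0}N_\alpha$.
\item If $\tilde v\in F$ is regular and lies on no wall, then $S_w(\tilde v)=S_wS_{\tilde v}^{-1}$. In particular, $\tilde v$ has the same walls and root spaces as $v$.
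\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is \eqref{conj} with $l=0$. By \eqref{transport}, each $S_x$ is symmetric for $\dot H$. So $\dot H$ is block diagonal, which gives (2). Also by \eqref{transport}, the $N_\beta$-block of $H$ is a function of $\ip{\beta}{q}$ alone. The same is then true of $\dot H$.

For (3), note that $U_u$ is a symmetric solution of the Riccati equation on $\nu$ along the line $\R u$. By Lemma \ref{riccati}, the $\nu$-valued parallel Jacobi fields along this line are exactly the fields $A^{-*}\eta$, with $\eta$ constant, that are annihilated by $U_u$. This condition says that $\dot HS_u\eta=0$ on $\R u$. Writing $\eta=\sum\eta_\beta$, it means that $\dot H\eta_\beta=0$ on $\R u$ whenever $\ip{\beta}{u}\neq0$. For such a root, $\ip{\beta}{q}$ takes all real values on $\R u$. So $\dot H\eta_\beta=0$ on all of $F$, and $\eta_\beta=0$ by Lemma \ref{kernel}(1). This proves (3).

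In (4) we have $F_{\tilde v}=F$ by (3). Applying \eqref{jet} to $Z_\eta$ at both $v$ and $\tilde v$ gives $S_w\eta=S_w(\tilde v)S_{\tilde v}\eta$.
\end{proof}

\section{Local Structure Near a Wall}\label{wall}

Assume now that $M$ is also real-analytic, is not flat, and has higher rank. Analyticity has two consequences that we use repeatedly.

First, $F_v$ is the kernel of the analytic field of operators $\int_0^1R^2\,dt$. So $\Reg$ is the set of vectors of minimal rank, and on it the projection onto $F$ is a quotient of globally analytic expressions. The number of roots is the largest rank of a matrix $(\tr S_w^{i+j})_{i,j\geq0}$. Hence $\Reg'$ is the set where this number is maximal, and its complement is a proper analytic subset. In particular, if $\Reg'$ meets an affine subspace of a tangent space, then it is dense in that subspace.

Second, $F_v$ is the common kernel of the operators $(\nabla^j_{v,\dots,v}R)(\cdot,v)v$, which are polynomial in $v$. So on each tangent space that meets $\Reg$, the map $v\mapsto F_v$ is rational.

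Since $M$ is not flat, vectors in $\Reg'$ have at least one root. Since $\dim F\geq2$, we can choose $v_0\in\Reg'$ and a root $\alpha$ so that the orthogonal projection of $v_0$ to the wall of $\alpha$ is nonzero and lies on no other wall. Continue $\alpha$ smoothly over a small neighborhood $\U\subset\Reg'$ of $v_0$ in $TM$ on which these conditions persist. For $v\in\U$ put
\[
L=F_v\cap\alpha^\perp,\qquad T=\R\alpha\oplus N_\alpha,\qquad N_*=\bigoplus_{\beta\neq\alpha}N_\beta,\qquad \pi(v)=v-\ip{\alpha}{v}\alpha.
\]
Then $L\perp T$ and $\dim T\geq2$. By Proposition \ref{roots}(3),
\begin{equation}\label{Fu}
F_u=L\oplus T
\end{equation}
for every nonzero $u\in L$ that lies on no other wall. This includes $u=\pi(v)$.

\subsection{Rotating a Flat About a Wall}

\begin{lem}\label{panel}
If $v\in\U$ and $x\in T$ is small, then $v+x$ has the same spaces $L$ and $T$ as $v$. Consequently $\pi(v+x)=\pi(v)$.
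\end{lem}

\begin{proof}
We work in a single fiber $T_pM$ and claim that $L$ has zero derivative in the directions of $L\oplus T=F\oplus N_\alpha$. For directions in $F$ this is Proposition \ref{roots}(4). Let $u$ be a section of $L$ and $n$ a section of $N_\alpha$. Since $S_un=0$, we have $\partial_nu\in F$. We must show that $\varphi(n)=\ip{\alpha}{\partial_nu}$ vanishes.

If $\dim N_\alpha\geq2$, we use the Codazzi argument familiar from hypersurface theory. For two sections $n,\tilde n$ of $N_\alpha$, the $N$-component of $\partial_n\partial_{\tilde n}u-\partial_{\tilde n}\partial_nu=\partial_{[n,\tilde n]}u$ is
\[
\frac{\varphi(\tilde n)n-\varphi(n)\tilde n}{\ip{\alpha}{v}}=S_u[n,\tilde n]^N.
\]
The left side lies in $N_\alpha$ and the right side in $N_*$. Taking $n$ and $\tilde n$ independent gives $\varphi=0$.

Suppose that $\dim N_\alpha=1$ and $\varphi(n)\neq0$. As $\varphi$ is tensorial in $u$, we may take $u$ on no other wall. Consider the map $(v,u)\mapsto u$ on the total space of $L$. The image of its differential contains $L$ and $\partial_nu$, hence $F$. Modulo $F$ it contains $S_uN=N_*$. So the map has rank at least $\dim M-1$, and its image contains a smooth hypersurface of $T_pM$. A rational map to a Grassmannian is regular outside a set of codimension two. Hence $F$ extends smoothly across some vector $u$ that lies in the wall $L$ of some $v\in\U$. But by Proposition \ref{roots}(4), the derivative $S_v(u+sv)=(S_u+s)^{-1}$ has the eigenvalue $1/s$ for small $s\neq0$. This contradiction proves the claim.

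By \eqref{Fu}, both $L$ and $T$ are now constant along curves tangent to $L\oplus T$. Given $x\in T$, consider the curve starting at $v$ whose velocity is the orthogonal projection of $x$ to $L\oplus T$. That space is constant along the curve, so the curve is $v+sx$.
\end{proof}

The map $\pi$ preserves the fibers of $TM$. Its derivative along the fiber vanishes on $T$, is the identity on $L$, and agrees with $S_u$ modulo $F$ on $N_*$, where $u=\pi(v)$. So $\pi$ has constant rank. After shrinking $\U$, its image $\V=\pi(\U)$ is a submanifold of $TM$, and the fibers of $\pi$ are connected open subsets of the affine spaces $u+T$. Thus $L$ and $T$ descend to smooth bundles over $\V$. Let $D$ be the tangent space of $\V\cap T_pM$ at $u$. The description of $d\pi$ shows that
\begin{equation}\label{D}
T_pM=D\oplus T.
\end{equation}

Let $v=u+x\in\U$, with $u=\pi(v)$ and $x\in T$. By Proposition \ref{roots}(1), $\pi(\phi_tv)$ is the parallel translate of $u$ along $\gamma_v$, and the parallel translate of $x$ stays in $T$. So the horizontal lift of $u+x$ at $u$ is tangent to $\V$. For fixed $u$, the vector $x$ ranges over an open subset of $T$. Hence the horizontal lift at $u$ of every $y\in\R u\oplus T$ is tangent to $\V$.

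For such $y$ and a section $n$ of $T$ over $\V$, let $\II(y,n)$ be the $T^\perp$-component of the covariant derivative of $n$ along this lift. This is bilinear in $y$ and the value of $n$. We have just seen that $\II(u+x,x)=0$ for $x$ in an open subset of $T$. Therefore
\begin{equation}\label{skew}
\II(u,x)=0,\qquad \II(x,x)=0\qquad\text{for all }x\in T.
\end{equation}

The next lemma reaches all directions in $T$, including those far from $\U$. In the rest of this section, $U_v$ again denotes the stable operator of the vector $v$.

\begin{lem}\label{all}
Let $u\in\V$, let $x\in T$ be nonzero, and let $n\in T$ be orthogonal to $x$. Then
\[
U_{u+x}x=0,\qquad U_{u+x}n\perp D,\qquad \II(x,n)=-(U_{u+x}n)^{T^\perp}.
\]
\end{lem}

\begin{proof}
Since $U$ is continuous and $\Reg'$ is dense in $u+T$, we may assume that $v=u+x\in\Reg'$.

For every $\tilde u\in\V$, the inclusion $L_{\tilde u}\subset F_{\tilde u+\tilde x}$ holds for $\tilde x$ in an open subset of $T_{\tilde u}$. By analyticity it holds for all $\tilde x\in T_{\tilde u}$. Comparing dimensions,
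\begin{equation}\label{rotate}
F_{\tilde u+\tilde x}=L_{\tilde u}\oplus\R\tilde x\qquad\text{whenever }\tilde u+\tilde x\in\Reg.
\end{equation}
In particular $x\in F_v$, so $U_vx=0$.

By \eqref{rotate}, the vectors of $L$ remain in $F$ when $v$ moves in the direction $n$. Thus $S_w(v)n=0$ for all $w\in L$. It follows that $\hat\alpha=x/|x|$ is a root of $v$ whose root space contains $T\cap x^\perp$. By \eqref{Fu} and Proposition \ref{roots}(3), this root space is exactly $T\cap x^\perp$.

Given $d\in D$, take a curve $u(s)$ in $\V\cap T_pM$ with initial velocity $d$, and a curve $x(s)\in T_{u(s)}$ starting at $x$. Since $u(s)\in F_{u(s)+x(s)}$, we have $d\in F_v+S_u(v)N_v$. The image of $S_u(v)$ lies in the sum of the root spaces other than $N_{\hat\alpha}$. By Proposition \ref{roots}(2), $\ip{U_vn}{d}=0$.

Finally, parallel translation of the pair $(u,x)$ along $\gamma_{u+x}$ defines a flow on $TM\oplus TM$. By \eqref{skew}, its generator is tangent to the total space of the bundle $T$ over $\V$. So for small $t$ we have $u(t)\in\V$ and $x(t)\in T_{u(t)}$. As above, the root space of $x(t)/|x|$ is then $T_{u(t)}\cap x(t)^\perp$. By Proposition \ref{roots}(1), $A^{-*}(t)n$ is a section of $T$ along $u(t)$. Its initial derivative is $-U_vn$. Together with $\II(u,n)=0$, this gives the last formula.
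\end{proof}

\subsection{Orthogonality}

\begin{prop}\label{II}
The form $\II$ vanishes.
\end{prop}

\begin{proof}
Fix $u\in\V$ and $e\in T^\perp$. By \eqref{D}, there is $K\in T$ with $e+K\in D$. By \eqref{skew}, the form $J(x,n)=\ip{\II(x,n)}{e}$ on $T$ is skew. Lemma \ref{all} gives, for $x\neq0$ and $n\perp x$,
\begin{equation}\label{key}
J(x,n)=-\ip{U_{u+x}n}{e}=\ip{U_{u+x}n}{K}=\ip{U_{u+x}n}{K-x}.
\end{equation}
If $K=0$, this shows that $J=0$. Otherwise, take $x=K$ in \eqref{key} to see that $J(K,\cdot)=0$.

Now let $a,b\in T$ be orthogonal to $K$. Take $x=K+\varepsilon a$, and let $n_\varepsilon$ be the orthogonal projection of $b$ to $T\cap x^\perp$. Then \eqref{key} becomes
\[
\varepsilon J(a,n_\varepsilon)=-\varepsilon\ip{U_{u+K+\varepsilon a}\,n_\varepsilon}{a}.
\]
Divide by $\varepsilon$ and let $\varepsilon\to0$. The continuity of $U$ gives
\[
J(a,b)=-\ip{U_{u+K}\,b}{a}.
\]
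The left side is skew and the right side is symmetric. Hence $J=0$.
\end{proof}

\begin{prop}\label{orth}
At every $u\in\V$, we have $D\perp T$.
\end{prop}

\begin{proof}
Let $v\in\U$. By Proposition \ref{II}, $T$ is parallel along $\gamma_v$ for small times. Since $\alpha$ is parallel, so is $N_\alpha$. As $N_\alpha$ is also transported by $A^{-*}$, it is invariant under $U$.

For $\eta\in N_*$, let $k(t)$ be the orthogonal projection of $A^{-*}\eta$ to $N_\alpha$. The orthogonal projection to $N_\alpha$ is parallel and commutes with $U$. It annihilates $UA^{-*}\eta$ by Proposition \ref{roots}(2). Hence $k'=0$ and $Uk=0$. The Riccati equation gives $Rk=0$ for small times, and so for all times by analyticity. Thus $k\in F\cap N=0$, and $N_*\perp N_\alpha$.

Write $v=u+x$. Since $D\subset F+N_*$, we conclude that $D$ is orthogonal to $N_\alpha=T\cap x^\perp$. With $u$ fixed, $x$ ranges over an open subset of $T$. As $\dim T\geq2$, these hyperplanes span $T$.
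\end{proof}

\section{Rigidity Theorems}\label{rigidity}

\subsection{Existence of Flats}

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{flat}, every regular vector is tangent to a $2$-flat. If $M$ has bounded asymptote, every regular vector is tangent to a $k$-flat. Regular vectors are dense and limits of flats are flats, so the same holds for every nonzero vector.
\end{proof}

\subsection{Euclidean Rank Rigidity}
We use two classical results. For a real-analytic metric, the holonomy algebra at $p$ is spanned by the curvature endomorphisms at $p$ and their iterated covariant derivatives \cite[Chapters II.10 and III.9]{KN}. By the theorem of Berger and Simons \cite{Be,Si}, a complete, simply connected, irreducible manifold whose holonomy group is not transitive on the unit sphere is a symmetric space of rank at least two.

\begin{proof}[Proof of Theorem \ref{A}]
In a product or a symmetric space of rank at least two, every geodesic lies in a $2$-flat. So these spaces have higher rank.

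Conversely, suppose that $M$ has higher rank. By Lemma \ref{riccati}, $\dim F_v\geq2$ for all $v\neq0$. If $M$ is flat, its universal cover is a product. Otherwise Section \ref{wall} applies. On $\U$ consider the distance to the wall,
\[
g(v)=\ip{\alpha}{v}=|v-\pi(v)|.
\]
The derivative of $\pi$ along the fiber takes values in $D$, which is orthogonal to $\alpha$ by Proposition \ref{orth}. So the vertical gradient of $g$ is $\alpha$. Let $\theta$ be its horizontal gradient.

By Proposition \ref{roots}(1), $g$ is constant along geodesics. Hence $\ip{\theta}{J}+\ip{\alpha}{J'}$ is constant for every Jacobi field $J$. Differentiate this expression for a field with $J(0)=0$. The result is $\theta=-\alpha'=0$.

Thus every horizontal vector field annihilates $g$ on $\U$, and so does every iterated bracket of such fields. For an endomorphism field $X$ on $M$, let $\hat X$ be the vertical vector field $v\mapsto Xv$. The bracket of the horizontal lifts of $a$ and $b$ has vertical part $-\widehat{R(a,b)}$. The bracket of the horizontal lift of $c$ with $\hat X$ is $\widehat{\nabla_cX}$. It follows that
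\[
\ip{Xv_0}{\alpha}=0
\]
for every $X$ in the holonomy algebra at the foot point of $v_0$. Since $\pi(v_0)\neq0$, the vector $\alpha$ is not a multiple of $v_0$. So the holonomy orbit of $v_0$ is not open in its sphere, and the holonomy group of the universal cover is not transitive.

If this group is reducible, the universal cover is a Riemannian product by de Rham's theorem. If it is irreducible, the universal cover is a symmetric space of rank at least two.
\end{proof}

\end{document}
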